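\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Gain}{Gain}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\II}{\mathbb I}
\newcommand{\sA}{\mathsf A}
\newcommand{\sR}{\mathsf R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
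\newcommand{\step}[1]{\smallskip\noindent\textbf{#1.}\enspace}

\begin{document}
\title{Sharp thresholds for extremal properties of random discrete structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The thresholds for Szemer\'edi's theorem in random sets of integers and for Tur\'an-type problems in random hypergraphs were located up to a constant factor by Schacht and by Conlon and Gowers. We show that these thresholds are sharp. For strictly $2$-balanced graphs $F$, which include all cliques and cycles, we also show that the threshold constant exists: for $q=cn^{-1/m(F)}$ the ratio $\ex(G(n,q),F)/e(G(n,q))$ converges in probability for every $c>0$, and the limit decreases strictly in $c$ as long as it exceeds the Tur\'an density.
\end{abstract}
\maketitle

\section{Introduction}

Many results in extremal combinatorics bound the size of the independent sets of a hypergraph. In Szemer\'edi's theorem the vertex set is $[n]$ and the edges are the arithmetic progressions of length $k$. In Tur\'an's theorem the vertex set is $E(K_n)$ and the edges are the copies of a fixed graph. We are interested in the probabilities $q$ for which such a bound is inherited by the random set $V_q$, which contains every vertex independently with probability $q$.

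Schacht~\cite{Sch} and Conlon and Gowers~\cite{CG} determined the order of magnitude $p_n$ of the threshold for a large class of these problems, and thereby proved a conjecture of Kohayakawa, \L uczak, and R\"odl~\cite{KLR}. They obtained constants $c<C$ such that asymptotically almost surely (a.a.s.) the property fails for $q\le cp_n$ and holds for $q\ge Cp_n$. Further proofs and extensions came from hypergraph containers~\cite{BMS,ST} and from dense model theorems~\cite{ABLM,Nen}. All of them leave a gap between $c$ and $C$, and the question of sharpness was raised in~\cite{CG}.

For the corresponding Ramsey properties, sharp thresholds have been derived from Friedgut's criterion~\cite{Fri}. The most general result is due to Friedgut, Kuperwasser, Samotij, and Schacht~\cite{FKSS}. It requires a transitive symmetry group and gives a threshold $c(n)p_n$, where the convergence of $c(n)$ is left open. For extremal problems, the exact structure of the largest $F$-free subgraph has been studied at densities which exceed $p_n$ by a polylogarithmic factor~\cite{DK,HS}. At densities of order $p_n$, Jenssen, Perkins, Potukuchi, and Simkin~\cite{JPPS} and Kwan and Pham~\cite{KP} studied the probability that the random graph itself is $F$-free. Those results do not determine the size of its largest $F$-free subgraph.

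We close the gap between $c$ and $C$ in two steps. First we show that all the thresholds determined in~\cite{Sch} are sharp (Theorems~\ref{thm:arith} and~\ref{thm:hyp}). This follows from a strengthening of the general transference theorem of~\cite{Sch}, which needs no additional hypothesis (Theorem~\ref{thm:strict}). Then we show that for strictly $2$-balanced graphs the threshold has the form $c^*p_n$, with $c^*$ independent of $n$ (Theorem~\ref{thm:const}). Limits of this kind are usually obtained by interpolation, as in the work of Bayati, Gamarnik, and Tetali~\cite{BGT}. That method relies on a convexity property which subgraph counts lack, and we use a different argument.

\section{New results}

\subsection{Szemer\'edi's theorem and related problems}
We consider the following three properties of a set $X\subseteq V_n$.
\begin{itemize}
\item[(a)] Let $F\subseteq\mathbb N^\ell$ be finite with $|F|\ge3$, let $\eps\in(0,1)$, $V_n=[n]^\ell$, and $p_n=n^{-1/(|F|-1)}$. The property is that every $Y\subseteq X$ with $|Y|\ge\eps|X|$ contains a homothetic copy of $F$. Szemer\'edi's theorem corresponds to $F=[k]$.
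\item[(b)] Let $A$ be an irredundant, density regular $\ell\times k$ integer matrix of rank $\ell$ (see~\cite{Sch}), let $\eps\in(0,1/2)$, $V_n=[n]$, and $p_n=n^{-1/m(A)}$. Here
\[
m(A)=\max_{W\subseteq[k],\,|W|\ge2}\frac{|W|-1}{|W|-1+\rank(A_{[k]\setminus W})-\ell},
\]
and the index selects columns. The property is that every $Y\subseteq X$ with $|Y|\ge\eps|X|$ contains a solution of $Ax=0$ with distinct entries.
\item[(c)] Let $\eps\in(0,1/2)$, $V_n=[n]$, and $p_n=n^{-1/2}$. The property is that every $Y\subseteq X$ with $|Y|\ge(1/2+\eps)|X|$ contains distinct $x,y,z$ with $x+y=z$.
\end{itemize}

\begin{theorem}\label{thm:arith}
For each of the properties {\rm(a)--(c)} there is a sequence $\hat q_n=\Theta(p_n)$ such that for every $\delta>0$ and every sequence with $q_n|V_n|\to\infty$ we have
\[
\lim_{n\to\infty}\PP(V_{n,q_n}\text{ has the property})=
\begin{cases}0,&\text{if }q_n\le(1-\delta)\hat q_n,\\ 1,&\text{if }q_n\ge(1+\delta)\hat q_n.\end{cases}
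\]
\end{theorem}

\subsection{Extremal problems for hypergraphs}
Let $F$ be an $\ell$-uniform hypergraph, $\ell\ge2$. We write $\ex(G,F)$ for the largest number of edges in an $F$-free sub-hypergraph of $G$, and $\pi(F)$ for the Tur\'an density of $F$. Let $m(F)$ be the maximum of $(e(F')-1)/(v(F')-\ell)$ over all $F'\subseteq F$ with $v(F')>\ell$.

\begin{theorem}\label{thm:hyp}
Let $F$ have a vertex of degree at least two and let $\eps\in(0,1-\pi(F))$. There is a sequence $\hat q_n=\Theta(n^{-1/m(F)})$ such that for every $\delta>0$ and $G=G^{(\ell)}(n,q_n)$ with $q_nn^\ell\to\infty$ we have
\[
\lim_{n\to\infty}\PP\big(\ex(G,F)\le(\pi(F)+\eps)e(G)\big)=
\begin{cases}0,&\text{if }q_n\le(1-\delta)\hat q_n,\\ 1,&\text{if }q_n\ge(1+\delta)\hat q_n.\end{cases}
\]
\end{theorem}

\subsection{The threshold constant}
We call a graph $F$ \emph{strictly $2$-balanced} if it contains a cycle and the maximum defining $m(F)$ is attained only by $F$ itself.

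\begin{theorem}\label{thm:const}
For every strictly $2$-balanced graph $F$ there is a continuous, non-increasing function $f_F$ on $(0,\infty)$ such that for every $c>0$ and $G=G(n,cn^{-1/m(F)})$ we have
\[
\frac{\ex(G,F)}{e(G)}\longrightarrow f_F(c)\qquad\text{in probability.}
\]
For every $\eps\in(0,1-\pi(F))$ the equation $f_F(c^*)=\pi(F)+\eps$ has exactly one solution, and Theorem~\ref{thm:hyp} holds with $\hat q_n=c^*n^{-1/m(F)}$.
\end{theorem}

We do not obtain a closed formula for $c^*$, and we do not prove the convergence of $\hat q_n/p_n$ in the remaining cases of Theorems~\ref{thm:arith} and~\ref{thm:hyp}. In Section~\ref{sec:new} we deduce the three theorems from the results stated in the next section.

\section{Main technical results}

Let $\mathbf H=(H_n=(V_n,E_n))$ be a sequence of non-empty $k$-uniform hypergraphs, $k\ge2$. We recall the two hypotheses used in~\cite{Sch}.

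\begin{definition}
The sequence $\mathbf H$ is \emph{$\alpha$-dense} if for every $\eps>0$ there is $\zeta>0$ such that, for large $n$, any $(\alpha+\eps)|V_n|$ vertices span at least $\zeta|E_n|$ edges.
\end{definition}

\begin{definition}
Let $\deg_i(v,U)$ count the edges through $v$ with at least $i$ further vertices in $U$. For $\mathbf p=(p_n)$, the sequence $\mathbf H$ is \emph{$(K,\mathbf p)$-bounded} if for large $n$, all $q\ge p_n$, and all $i\in[k-1]$,
\[
\EE\sum_{v\in V_n}\deg_i^2(v,V_{n,q})\le Kq^{2i}|E_n|^2/|V_n|.
\]
\end{definition}

Let $\ind(U)$ be the independence number of $H_n[U]$ and set
\[
f_n(q)=\frac{\EE\ind(V_{n,q})}{q|V_n|}.
\]
Clearly $qf_n(q)$ is non-decreasing. Thinning $V_{n,q}$ together with a largest independent subset shows that $f_n$ is non-increasing. Our first technical result says that it decreases at a uniform rate.

\begin{theorem}\label{thm:strict}
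Let $\mathbf H$ be $\alpha$-dense and $(K,\mathbf p)$-bounded with $p_n|V_n|\to\infty$. For all $c,\eps>0$ and $\delta\in(0,1)$ there is $\eta>0$ such that for every sequence with $cp_n\le q_n=o(1)$ and all large $n$,
\[
f_n(q_n)\ge\alpha+\eps\quad\Longrightarrow\quad f_n\big((1-\delta)q_n\big)\ge f_n(q_n)+\eta.
\]
\end{theorem}

Since $f_n\le1$, repeated application with $\delta=1/2$ gives a constant $C$ such that $f_n(q_n)<\alpha+\eps$ whenever $Cp_n\le q_n=o(1)$ and $n$ is large. Together with~\eqref{eq:conc} below this recovers~\cite[Theorem~3.3]{Sch}, whose assumption $p_n^k|E_n|\to\infty$ implies $p_n|V_n|\to\infty$.

\begin{theorem}\label{thm:limit}
Let $F$ be a strictly $2$-balanced graph and let $H_n$ be the hypergraph of copies of $F$ on the vertex set $E(K_n)$. Then $f_n(cn^{-1/m(F)})$ converges for every $c>0$.
\end{theorem}

\subsection{Probabilistic tools}
We write $\HH$, $\II$, and $\KL$ for entropy, mutual information, and relative entropy, and $h_2$ for the binary entropy function. Logarithms are natural. If a function $g$ of $s$ independent variables changes by at most $C$ with each variable, then the bounded differences inequality gives, for any other law $Q$ of these variables,
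\begin{equation}\label{eq:transport}
\EE_Qg\le\EE g+C\sqrt{s\KL(Q\|\PP)/2}.
\end{equation}
If $g(V_q)$ changes by at most $C$ when one element is added, then Bernstein's inequality for martingales gives, for $0<\eps\le1$,
\begin{equation}\label{eq:conc}
\PP\big(|g-\EE g|\ge\eps Cq|V|\big)\le2\exp(-\eps^2q|V|/3).
\end{equation}
We also use the inequalities of Pinsker, Harris, and Efron and Stein.

\subsection{Proof of Theorem~\ref{thm:strict}}
By monotonicity we may assume $\delta\le1/4$ and prove the conclusion with $(1-\delta)^2$ in place of $1-\delta$. We suppress the index $n$ and set $m=\lfloor q|V|\rfloor$, $s=\lceil\delta m\rceil$, and $r=m-s$.

Let $v_1,\dots,v_m$ be independent uniform vertices. A set of indices is \emph{independent} if the corresponding vertices span no edge. Since $m\to\infty$ and $q\to0$, any $j\le m$ of these samples can be coupled with $V_{j/|V|}$ with $o(m)$ expected discrepancies. Let $\sigma\in\{0,1\}^m$ indicate a largest independent set of indices, chosen uniformly at random. The pairs $(v_j,\sigma_j)$ are exchangeable and $\vartheta:=\EE\sigma_1=f(q)+o(1)$. Put $a_j=\HH(\sigma_{\le j}\mid v_{\le j})$.

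\begin{claim}\label{cl:ent}
We have $a_r\ge\gamma m$, where $\gamma>0$ depends only on $\mathbf H,K,c,\eps$, and $\delta$.
\end{claim}

\begin{proof}
Let $\cP=(v_j,\sigma_j)_{j\le r}$. Then $\II(\cP;v_{>r})\le a_r$. As the $v_j$ are independent and exchangeable with their labels, $\II(\cP;v_{r+1})\le a_r/s$. The entropy of the first $j$ pairs equals $j\log|V|+a_j$ and is concave in $j$, so $a_{r+1}-a_r\le a_r/r$. Hence
\[
\HH(\sigma_{r+1}\mid\cP,v_{r+1})=a_{r+1}-a_r+\II(\cP;v_{r+1})\le2a_r/s.
\]
Let $A(\cP)$ consist of those $v$ with $\PP(\sigma_{r+1}=1\mid\cP,v_{r+1}=v)\ge1/2$. Call $j>r$ a \emph{mistake} if $\sigma_j\ne1_{A(\cP)}(v_j)$. Since $\min\{x,1-x\}\le h_2(x)$, we expect at most $2a_r$ mistakes.

For $A\subseteq V$ let $\tau(A)$ be the least number of indices whose removal makes $\{j>r:v_j\in A\}$ independent. Suppose that $A$ is fixed and $|A|\ge(\alpha+\eps/2)|V|$, so that $A$ spans at least $\zeta|E|$ edges. Let $q'=s/|V|$ and let $T$ be a smallest set meeting all edges inside $A\cap V_{q'}$. By the Cauchy--Schwarz inequality,
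\[
(\zeta q'^k|E|)^2\le\EE|T|\cdot\EE\sum_{v\in V_{q'}}\deg^2_{k-1}(v,V_{q'})
\le\EE|T|\cdot Kq'\max\{q',p\}^{2k-2}\frac{|E|^2}{|V|}.
\]
As $q'\ge c\delta p/2$, we obtain $\EE\tau(A)\ge\xi s$ for some constant $\xi>0$. Thus for \emph{every} fixed $A$ the function
\[
g(A,v_{>r})=|\{j>r:v_j\in A\}|-\tau(A)/\xi
\]
has mean at most $(\alpha+\eps/2)s$. It changes by at most $C=1+1/\xi$ with each $v_j$. Moreover, $\tau(A(\cP))$ is at most the number of mistakes. Applying~\eqref{eq:transport} conditionally on $\cP$ gives
\[
\vartheta s-2Ca_r\le\EE g(A(\cP),v_{>r})\le(\alpha+\eps/2)s+C\sqrt{sa_r/2}.
\]
The claim follows from $\vartheta\ge\alpha+\eps-o(1)$.
\end{proof}

We use this entropy to bias a thinning towards $\sigma$. For $j\le r$ let $x_j=\PP(\sigma_j=1\mid v_{\le r},\sigma_{<j})$, and retain $j$ with probability $1-\delta+\delta(\sigma_j-x_j)$, using fresh randomness. Given $v_{\le r}$, $\sigma_{<j}$, and the earlier decisions, $j$ is retained with probability exactly $1-\delta$. Hence the retained indices form a binomial subset of $[r]$ which is independent of $v_{\le r}$. The expected number of retained $j$ with $\sigma_j=1$ is
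\[
(1-\delta)\vartheta r+\delta\sum_{j\le r}\EE x_j(1-x_j)\ge(1-\delta)\vartheta r+\frac{\delta a_r^2}{4r},
\]
because $a_r=\sum_j\EE h_2(x_j)$ and $h_2(x)\le2\sqrt{x(1-x)}$. By Claim~\ref{cl:ent}, $f((1-\delta)^2q)\ge f(q)+\delta\gamma^2/4-o(1)$. \qed

\section{Proof of Theorem~\ref{thm:limit}}

Fix $F$ and $c$. Let $k=e(F)$, $p=cn^{-1/m(F)}$, $V=E(K_n)$, and $N=p|V|$. Since $m(F)>1$, the ratio $N/n$ grows like a positive power of $n$. We call the elements of $V$ \emph{points} and the copies of $F$ \emph{blocks}. Distances and balls refer to the hypergraph of blocks.

\step{Overview}
Suppose that large $F$-free subgraphs exist along some sequence of values of $n$. We record the local statistics of a nearly optimal solution. Along any other sequence we then generate a \emph{planted} graph together with a solution having these statistics. It suffices to show that the planted graph is close to $G(n,p)$ in relative entropy. Proposition~\ref{prop:A} shows that it is essentially at least as close as any random graph with a solution of the same local appearance. Proposition~\ref{prop:B} constructs such a graph along the original sequence, by slightly editing $G(n,p)$ and its solution.

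Several ingredients are adapted from earlier work. The comparison with a planted model goes back to~\cite{AC}. The functional $S$ below is an analogue of the entropies of Bowen~\cite{Bow} and of Bordenave and Caputo~\cite{BC}, and its relation to processes on random regular graphs is studied in~\cite{BBS}. Pinning and the cavity method are used as in~\cite{Mon,CKPZ}. The locality of messages is the notion of endogeny from~\cite{AB}.

\subsection{Local structure of the random graph}
We work along a non-principal ultrafilter, in the framework of~\cite{ES}, and show that $\lim f_n(p)$ does not depend on the ultrafilter. Sets and labellings are internal, that is, they are sequences indexed by $n$. Alphabets are finite and independent of $n$. Normalised quantities are identified with their limits, and ``almost surely'' (a.s.) refers to the Loeb measure.

A \emph{colouring} is a partition of $[n]$ into boundedly many classes. The colour of a point is the unordered pair of colours of its ends. A \emph{step function} of one or more points depends only on their colours. Let $\cD$ be the $\sigma$-algebra on $V$ generated by all colourings, and let $dv$ be the uniform measure. Conditioning on the \emph{position} of a point means conditioning on $\cD$.

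For a hypertree $T$, the \emph{density} of a family of embeddings of $T$ is the Radon--Nikodym derivative of its counting measure with respect to $p^{|T|}$ times the counting measure of all embeddings. Here $|T|$ is the number of points, and both measures are divided by $N$ and restricted to $\cD^{\otimes T}$. Weighted families have densities in the same way. On ordered blocks $e=(v_1,\dots,v_k)$ let $de$ be $p^k/(k!N)$ times the counting measure. On those with $v_1=v$ let $\kappa_v(de)$ be $p^{k-1}/(k-1)!$ times the counting measure. Both are finite and $dv\,\kappa_v(de)=k\,de$. Integrals of step functions depend only on the measures of the colour classes.

A piece of \emph{advice} is a colouring together with a finite table of rational numbers. For each table there are only $\exp(O(n))=\exp(o(N))$ possibilities. If all outcomes in a set of positive probability admit suitable advice, then countable additivity, inner approximation by internal sets, and the pigeonhole principle give an internal subevent of probability at least $\exp(-o(N))$ on which the same advice works. We refer to conditioning on it as \emph{fixing the advice}.

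A graph is \emph{$K$-tame} if it is contained in an outcome of $G(n,Kp)$ outside a certain null set. We choose these null sets so that the next two lemmas hold and so that, by Fubini's theorem, the union of a tame graph with an independent $G(n,K'p)$ is a.s.\ tame. A random graph $G$ is called $K$-tame if this holds a.s.\ and $|G|/N$ is bounded in $L^2$. A \emph{local function} is a bounded function of the isomorphism type of a rooted ball of fixed radius, including its colours, labels, and marks.

\begin{lemma}\label{lem:local}
Let $G$ be tame and labelled.
\begin{itemize}
\item[(a)] Fix $r$. Let the \emph{load} of $v$ be $p$ times the number of $w\in V$ within distance $r$ of $v$ in $G+v+w$. The load of $v$ and the size of its $r$-ball in $G+v$ are at most $n^{o(1)}$ and have bounded moments of every order, both over $v\in V$ and over $v\in G$ (with weight $1/N$). Almost all these balls are hypertrees.
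\item[(b)] Add an independent copy $\Pi$ of $G(n,Kp)$, and put independent marks on points and blocks. For every local function $\Phi$, a.s.\ the sums $N^{-1}\sum_{x\in G\cup\Pi}\Phi(x)$ and $|V|^{-1}\sum_{v\in V}\Phi(v)$ equal their expectations, simultaneously for all colourings.
\item[(c)] Let $d(v,\ell)$ be the density of the points with label $\ell$. For uniform $v\in V$, given its position, the blocks through $v$ in $G+v$, recorded by the labels of their other points, form a Poisson process with intensity $\prod_{i\ge2}d(v_i,\ell_i)\,\kappa_v(de)$.
\end{itemize}
\end{lemma}

By (a), changing few points changes few balls. By (b), all densities of $T$ in a $K$-tame graph are at most $K^{|T|}$. The labels in (c) are arbitrary, so they may include colours and types of balls.

\begin{proof}
(a) Build a connected family of blocks one block at a time. A block meeting the union of its predecessors in $F'$ multiplies the expected count by $O(n^{v(F)-v(F')}p^{k-e(F')})$. This is $O(1)$, and it is $o(1)$ unless $F'$ is a single edge or all of $F$. By strict balancedness, gluing copies of $F$ along single edges in a tree-like way creates no further copy. Markov's inequality now gives (a).

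(b) For $\gamma>0$, the event that all balls and loads are at most $n^\gamma$ is decreasing in $\Pi$ and holds a.s. On it, $N$ times either sum is $O(n^\gamma)$-Lipschitz in $\Pi$ and in the marks. Apply bounded differences to the marks and~\eqref{eq:conc} to a Lipschitz extension of the conditional mean. The failure probability $\exp(-\Omega(Nn^{-2\gamma}))$ beats the number of colourings if $\gamma$ is small.

(c) We compare factorial moments, with the colour of $v$ prescribed. By (a) it suffices to count copies of graphs $J$ obtained by gluing copies of $F$ along one edge and deleting that edge. We have $m(J)<m(F)$. Indeed, a subgraph $J'$ containing both ends of the deleted edge has at most $m(F)(v(J')-2)$ edges, and any other subgraph consists of proper subgraphs of $F$ sharing at most one vertex.

The required counting lemma is of the type proved in~\cite{CG,ABLM,Nen}. We include a sampling argument similar to that of~\cite{Nen}. Let $G\subseteq\Gamma=G(n,Kp)$. Give each edge $i$ of $J$ a weight function $w_i$, which is either bounded by $K$ or equal to $p^{-1}1_A$ with $A\subseteq\Gamma$. Let $t(w)$ be the average weight of an embedding. Choose $\gamma>0$ with $p'=pn^{-\gamma}\ge n^{-1/m(J)}$.

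Fix an edge $i_0$. For $i\ne i_0$ sample independent sets $T_i\subseteq V$ with inclusion probabilities $p'w_i$. Let $\psi(v)$ be the average of $\prod_{i\ne i_0}1_{T_i}/p'$ over the embeddings with $i_0\mapsto v$, including the colour restriction. Then $\EE\langle w_{i_0},\psi\rangle=t(w)$. Bound all weights by $\bar w=K+p^{-1}1_\Gamma$ and classify pairs of embeddings by their intersection $J'$. Since $n^{v(J')-2}p'^{\,e(J')-1}\ge1$ for $e(J')\ge1$, a.s.\ $\Gamma$ is such that, for all $w$, the variance of $\langle w_{i_0},\psi\rangle$ is $o(1)$ and $\EE\langle\bar w,\psi^2\rangle=O(1)$. So we can fix sets $T_i$ of size at most $n^{-\gamma/2}N$ for which $\psi$ computes $t(w)$ up to $o(1)$, for any two given choices of $w_{i_0}$, and $\langle\bar w,\psi^2\rangle=O(1)$.

There are only $\exp(o(N))$ such functions $\psi$. By Chernoff's inequality, $\Gamma$ a.s.\ has density $K$ with respect to the $\sigma$-algebra generated by $\cD$ and all their level sets. Replacing $w_{i_0}=p^{-1}1_A$ by the density of $A$ with respect to this $\sigma$-algebra therefore gives a weight bounded by $K$ and preserves $t(w)$. We do this for every edge in turn. Once all weights are bounded, Fubini's theorem allows us to replace them by their conditional expectations on $\cD$. This yields the Poisson moments.
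\end{proof}

The next lemma says that independent extra points reveal nothing beyond colours.

\begin{lemma}\label{lem:fresh}
Let $G\cup B$ be tame, let $\Pi$ be an independent copy of $G(n,Kp)$, and let $\Phi$ be local with $|\Phi|\le1$. Then $\EE_\Pi\Phi(x;G\cup\Pi+x)$ can be approximated arbitrarily well, in mean over $x\in B$ and over $x\in V$, by a local function $\Phi'(x;G+x)$ with $|\Phi'|\le1$. This holds for arbitrary labels on $x$ and its blocks, and $\Phi'$ depends on $G$ only through the densities of its balls.
\end{lemma}

\begin{proof}
Split $\Pi$ into $s$ independent layers. Let $G'$ be the union of $G$ and all layers but the last. Up to a mean error $O(s^{-2})$, averaging over the last layer adds to $\Phi(x;G'+x)$ the term
\[
\frac Ks\sum_y\sum_\tau\psi_\tau(y)\big(\Phi(\text{ball with a branch of type $\tau$ attached at }y)-\Phi(\text{ball})\big).
\]
Here $y$ runs over the ball of $x$, and $\psi_\tau(y)$ is $p$ times the number of $v$ whose addition attaches such a branch. The error bound follows from Lemma~\ref{lem:local}(a) and depends on $\Phi$ only through its radius.

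For any $A\subseteq G'\cup B$ we compute $\sum_{y\in A}\psi_\tau(y)$ by summing over $v$ and using Lemma~\ref{lem:local}(c). The result is $N\int d_A\bar\psi_\tau\,dv$, where $d_A$ is the density of $A$ and $\bar\psi_\tau$ is a bounded $\cD$-measurable function determined by the ball densities of $G'$. By Lemma~\ref{lem:local}(b) it is deterministic. As $A$ is arbitrary, $\psi_\tau=\bar\psi_\tau$ at almost all points of $G'\cup B$. Adding an independent sample to $B$ gives the same at almost all points of $V$.

Now keep finitely many types $\tau$, approximate $\bar\psi_\tau$ by step functions, and truncate at $\pm1$. This gives a local function of the same radius. Repeating this for all layers costs $O(1/s)$.
\end{proof}

\subsection{The planted process}
Fix an integer $D$. A \emph{frame} is a graph $G\subseteq V$ in which every block is assigned, at each of its points, a \emph{slot} from $[D]$. Let $P$ be the law of $G(n,p)$ with independent uniform slots. A frame is \emph{proper} if the blocks through each point occupy distinct slots. The unoccupied slots are \emph{open}. Blocks and open slots are called \emph{factors}, so every point of a proper frame lies in exactly $D$ factors. A \emph{configuration} $\omega=(G,X)$ is a proper frame with a labelling $X\colon G\to L$. For a random configuration we set
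\[
\Ent(\omega)=\big(\HH(X\mid G)-\KL(G\|P)\big)/N.
\]

A \emph{port} is a pair $a=(\ell,j)\in L\times[D]$. The \emph{statistic} $\theta=(d,b)$ of a tame configuration consists of the densities $d(v,\ell)$ of points with label $\ell$ and $b(e,a_1,\dots,a_k)$ of blocks with given ports. We write $d(v,a)=d(v,\ell)$ and $d_*=\sum_\ell d$. The occupied and the open ports have densities
\[
u(v,a)=\int\sum_{a_2,\dots,a_k}b(e,a,a_2,\dots,a_k)\,\kappa_v(de)\qquad\text{and}\qquad o=d-u.
\]
With $\mathsf h(g)=-\int\sum g\log g$, where $d$ is summed over labels and $b,o$ over ports, define
\[
S(\theta)=\mathsf h(b)+\mathsf h(o)-(D-1)\mathsf h(d)+\int(d_*-1)\,dv-\int\Big(\prod_id_*(v_i)+(k-1+k\log D)\sum b\Big)de.
\]
This is $L^1$-continuous on bounded statistics with a fixed alphabet. We write $S(X)$ for its value at the statistic of a labelling $X$. If $S_0$ is the value for the constant labelling, then
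\begin{equation}\label{eq:S}
S(X)=S_0+\int_\phi\HH(X_\phi\mid\phi)-(D-1)\int_x\HH(X_x\mid x).
\end{equation}
Here the integrals run over factors and points, each with weight $1/N$. The entropies are those of the empirical law given the positions and, for a factor, its slots.

A statistic is \emph{soft} if $d$ and $b$ are step functions, $b$ is symmetric, and $d,b,o>0$. It need not come from a configuration. A \emph{move} adds a new point $v$, gives it a label $\ell$, and assigns slots to all new blocks so that the frame stays proper. For soft $\theta$ put $o_t=d-t^{k-1}u$ and $z(v)=\int\prod_{i\ge2}d_*(v_i)\kappa_v(de)$. The \emph{planted process} $\omega^\theta=(G^\theta,X)$ starts empty and at time $t\in[0,1]$ performs each available move at rate $p\lambda$, where
\begin{equation}\label{eq:rate}
\lambda=\exp\big(t^{k-1}z(v)\big)\,d(v,\ell)\prod_{j\text{ open at }v}\frac{o_t(v,(\ell,j))}{d(v,\ell)}\prod_{e\ni v}\frac{b(e,a_1,\dots,a_k)}{d(v,\ell)\prod_{i\ge2}o_t(v_i,a_i)}.
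\end{equation}
These numbers are bounded away from $0$ and $\infty$, so $G^\theta$ is tame.

A configuration is \emph{timed} if its points have arrival times in $[0,1]$, and $\omega_t$ denotes the part which arrived before $t$. For a function $\Phi$ of a move and its time, let
\[
\sA(\Phi)=\frac1N\sum_{\text{moves made}}\Phi,\qquad\sR(\Phi)=\frac1{|V|}\int_0^1\sum_{\text{moves available}}\lambda\Phi\,dt.
\]
A \emph{test} is a local function $\Phi$ of the untimed ball around the new point, piecewise constant in $t$, with $|\Phi|\le1$. We say that $\omega$ \emph{$\gamma$-follows} $\theta$ if $|\sA(\Phi)-\sR(\Phi)|\le\gamma$ for all tests.

Let $\log\rho$ be a multiple of a test. The process with rates $p\rho\lambda$ has a density with respect to $P$, counting measure on labellings, and independent uniform times. Its logarithm, divided by $N$, is
\[
\Gain_\rho=\sA(\log\rho\lambda)-\sR(\rho)+1+\frac{k\log D}N\,|\{\text{blocks}\}|.
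\]
Relative entropy is non-negative, so every random configuration with independent uniform times satisfies
\begin{equation}\label{eq:gain}
\EE\Gain_\rho\le-\Ent(\omega).
\end{equation}
We say that $\omega$ \emph{grows along} $\hat\theta=(\hat d,\hat b)$ if $\omega_t$ has statistic $(t\hat d,t^k\hat b)$ for all $t$. By Lemma~\ref{lem:local}(b), a tame configuration with independent uniform times a.s.\ grows along its own statistic.

\begin{lemma}\label{lem:gain}
\begin{itemize}
\item[(a)] If a tame configuration grows along a soft $\theta$, then $\Gain_1=-S(\theta)$. This is stable under uniformly small $L^1$-errors in the statistics of $\omega_t$.
\item[(b)] For the statistic $\hat\theta$ of a tame configuration and $\delta>0$ there is a soft $\theta$ with $\|\theta-\hat\theta\|_1\le\delta$ and $|S(\theta)-S(\hat\theta)|\le\delta$, such that tame configurations growing along $\hat\theta$ satisfy $\Gain_1\ge-S(\hat\theta)-\delta$ and $\sR(1)\le\int\hat d_*+\delta$. If $\hat d_*\le1$, then $d_*\le1$.
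\item[(c)] Every tame random configuration satisfies $\Ent(G,X)\le\EE S(X)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\omega$ grows along $\hat\theta$. By Lemma~\ref{lem:local}(c),
\begin{equation}\label{eq:R}
\sR(1)=\int_0^1\!\!\int\exp\big(t^{k-1}(z-\hat z)\big)\sum_\ell d\prod_{j=1}^D\frac1d\Big(o_t+t^{k-1}\!\int\sum b\prod_{i\ge2}\frac{\hat o_t(v_i,a_i)}{o_t(v_i,a_i)}\,\kappa_v(de)\Big)dv\,dt.
\end{equation}
In $\sA(\log\lambda)$ a slot contributes $\log(o_t/d)$ when it is created open, and $-\log(o_t/d)$ when it is filled later. Therefore
\begin{equation}\label{eq:A}
\sA(\log\lambda)=\int\sum\hat d\log d+\int\sum\hat b\log\frac b{\prod_id}+\frac1k\int\hat d_*z+\int_0^1\!\!\int\sum(t\hat o_t)'\log\frac{o_t}d\,dv\,dt.
\end{equation}
For $\hat\theta=\theta$ we get $\sR(1)=\int d_*$, and integration by parts gives $\int_0^1(to_t)'\log(o_t/d)\,dt=o\log(o/d)+\frac{k-1}ku$. Using $u+o=d$ we obtain (a). The stability follows from the same integration by parts.

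For (b), first mix $\hat\theta$ with a small multiple $\eta$ of a constant soft statistic having $d_*=1$. Then $\hat o_t/o_t\le1/(1-\eta)$, which bounds~\eqref{eq:R}. As $\eta\to0$, \eqref{eq:A} converges by dominated convergence, since $(1-t^{k-1})d\le o_t\le d$. For fixed $\eta$ everything is bounded away from zero. We may then average over the classes of a sufficiently fine colouring, an operation which commutes with forming $u$ and $o$.

For (c), add independent uniform times. By (b), for almost every outcome there is advice describing rates with $\Gain_1\ge-S(X)-2\delta$. Finitely many tables suffice outside an event of arbitrarily small probability, and on that event we use one fixed table. The uniform mixture of these $\exp(o(N))$ processes has normalised log-density at least the largest of their gains. Hence~\eqref{eq:gain} holds for this maximum.
\end{proof}

The \emph{$\theta$-tree} has a root with position and label distributed according to the measure $d(v,\ell)\,dv$. Independently, each slot is open with probability $o/d$, or is occupied by a block with new points drawn from $b\,\kappa_v(de)/d$. The remaining slots of the new points are treated in the same way. A \emph{pattern} is a finite hypertree with labels and slots, in which some further slots are required to be open. For a pattern $T$ put
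\[
\varrho_T(t)=\prod_{\text{points}}td\;\prod_{\text{blocks}}\frac b{\prod_id}\;\prod_{\text{required open slots}}\frac{o_t}d.
\]
Then $\varrho_T(1)$ is the density of $T$ in the $\theta$-tree.

\begin{lemma}\label{lem:evolve}
Fix a soft $\theta$, a pattern $T$, and $K$. If a $K$-tame configuration $\gamma$-follows $\theta$, then for all $t$ the density of $T$ in $\omega_t$ is within $O(\gamma)$ of $\varrho_T(t)$ in $L^1$. The planted process a.s.\ $0$-follows $\theta$ and satisfies $\Ent(\omega^\theta)=S(\theta)$. Given its untimed configuration, its times have relative entropy $o(N)$ with respect to independent uniform times.
\end{lemma}

\begin{proof}
Weight the occurrences of $T$ by a step function bounded by $1$. The change in this count caused by a move is a bounded multiple of a test. Up to $O(\gamma)$ the count thus evolves with the drift given by~\eqref{eq:rate}, which we compute by Lemma~\ref{lem:local}(c).

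Suppose first that all patterns with at most $|T|$ points have the densities $\varrho(t)$. An occurrence is created when one of its points $x$ arrives and joins the components of $T-x$. Each component is a pattern with one more required open slot, whose factor $o_t$ cancels a denominator in~\eqref{eq:rate}. As in~\eqref{eq:R}, the exponential cancels and every unspecified slot at $x$ contributes $1$. So each $x\in T$ creates occurrences at rate $\varrho_T(t)/t$. A required open slot is filled at rate $(k-1)t^{k-2}u/o_t=-o_t'/o_t$. The drift is therefore $\varrho_T'(t)$.

In general the drift is given by the same formula in the actual densities of these finitely many patterns. It is built from products, integrals, and an exponential of bounded functions, so it is Lipschitz in $L^1$. Gronwall's inequality proves the first assertion.

For the planted process $\sA(\Phi)-\sR(\Phi)$ is a martingale with deviation probabilities $\exp(-\Omega(N))$, which beats the number of colourings. So it $0$-follows $\theta$ and grows along $\theta$. If $\Delta N$ is the relative entropy of its times, then $-S(\theta)=\EE\Gain_1=\Delta-\Ent(\omega^\theta)$. Lemma~\ref{lem:gain}(c) forces $\Delta=0$.
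\end{proof}

\subsection{The planted graph is closest to the random graph}
A soft statistic can be used along any other ultrafilter, by choosing a colouring with the same class measures.

\begin{proposition}\label{prop:A}
Let $\theta$ be soft with $d_*\le1$, and fix $K$, $\eps>0$, and two ultrafilters. There is $\gamma>0$ with the following property. If along the first ultrafilter a $K$-tame random timed configuration $(G',X')$ a.s.\ $\gamma$-follows $\theta$, then
\[
\KL(G^\theta\|P)/N\le\KL(G'\|P)/N+\eps,
\]
where the left-hand side is evaluated along the second ultrafilter.
\end{proposition}

\begin{proof}
We analyse the planted process $\omega=(G,X)$ and extract a local labelling rule which, through Lemma~\ref{lem:gain}(c), certifies its distance from $P$. We then apply this rule to $(G',X')$.

\step{Step 1: Pinning}
Give every point an independent exponential clock of rate one, and call the point \emph{pinned} if its clock rings before $h$. Let $\cG_h$ consist of the frame, the arrival times, and the pinned points with their labels. Write $\mu_x$ and $\mu_\phi$ for the conditional laws of the labels of a point and of a factor given $\cG_h$. Let $Y_x$ be the indicator function of $X_x$ if $x$ is pinned, and $Y_x=1$ otherwise.

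For every $n$ the function $\psi(h)=\HH(X\mid\cG_h)/N$ has derivative $-\EE\sum_x\HH(\mu_x)/N$. Its limit is therefore convex and $\log|L|$-Lipschitz. By Lemma~\ref{lem:evolve},
\begin{equation}\label{eq:KLpl}
\KL(G\|P)/N=\psi(0)-S(\theta).
\end{equation}
Fix a small $h>0$ at which $\psi$ is twice differentiable. Call a point \emph{late} if it arrives after $1-\delta$, where $\delta$ will tend to zero. We need four facts.

(i) \emph{Let $\mu^-_y$ be computed from $\omega_{1-\delta}$ and its pins. Then $\EE\sum_y\|\mu_y-\mu_y^-\|=o_\delta(1)N$.} The rates are bounded above and below, so the late moves carry information $O(\delta N)$ about the earlier labels. Omitting them changes $\psi$ uniformly by $O(\delta)$. By convexity the derivative at $h$ changes by $o_\delta(1)$, and Pinsker's inequality applies.

(ii) \emph{Weight the points by a continuous local function of the labels, slots, pins, and marginals $\mu_y$. Then a.s.\ restricting to late points multiplies the density by $\delta$.} Omitting the times does not change $\psi$. As in (i), almost all $\mu_y$ are thus determined up to $o(1)$ by the untimed data. For independent uniform times a deviation on some colour class has probability $\exp(-\Omega(N))$. The actual times are within relative entropy $o(N)$ of these.

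(iii) \emph{If $A\subseteq G$ is determined by $\cG_h$, then a.s.\ the weights $1_A(x)1[X_x=\ell]$ and $1_A(x)\mu_x(\ell)$ have the same density.} Let $Q$ be any advice with a fixed table, chosen as a function of $X$ and $\cG_h$. Running the clocks for a further time $\tau$ gives
\[
\frac1N\sum_x\HH(X_x\mid\cG_h,Q)\ge\frac{\psi(h)-\psi(h+\tau)-\HH(Q)/N}\tau.
\]
As $\HH(Q)=o(N)$ and $\tau$ is arbitrary, $Q$ changes almost no marginal. Taking for $Q$ a colouring with the largest discrepancy proves (iii). The set $A$ may also depend on further independent samples of $X$ given $\cG_h$.

(iv) \emph{For almost all $v\in V$, the labels of the neighbours of $v$ in $G+v$ have conditional law $\prod_y\mu_y$ up to $o(1)$.} For a second sample $\tilde X$, the squared $\ell^2$-distance between the two laws is the conditional mean of
\[
\prod_y1[X_y=\tilde X_y]-\prod_y\mu_y(X_y)-\prod_y\mu_y(\tilde X_y)+\prod_y\|\mu_y\|_2^2.
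\]
By (iii) and Lemma~\ref{lem:local}(c) the four products have the same average over $v$.

\step{Step 2: Messages}
For a point $x$ at position $v$ and a slot $j$ define the functions
\begin{equation}\label{eq:BP}
\begin{gathered}
Z_{x,j}(\ell)=\frac1{d(v,\ell)}\sum_{\ell_2,\dots,\ell_k}b\big(e,(\ell,j),a_2,\dots,a_k\big)\prod_{i\ge2}\frac{M_{y_i,j_i}(\ell_i)}{o(v_i,a_i)},\\
M_{x,j}(\ell)\propto o(v,(\ell,j))\,Y_x(\ell)\prod_{i\ne j}Z_{x,i}(\ell).
\end{gathered}
\end{equation}
Here the block $e$ in slot $j$ has further points $y_i$ with slots $j_i$, we write $a_i=(\ell_i,j_i)$, and $M_{x,j}$ is a probability vector. If $j$ is open, we set $Z_{x,j}=o/d$. All $Z_{x,j}$ are bounded away from $0$ and $\infty$.

For an outcome of the process, let $\nu_{v,a}$ be the empirical law of $\mu_y$ among the open ports $a$ at position $v$. We claim that a.s.\ $\nu$ is a fixed point of~\eqref{eq:BP}. That is, if the other slots of $x$ are filled as in the $\theta$-tree and the incoming $M$ are independent with laws $\nu$, then $M_{x,j}$ has law $\nu_{v,(X_x,j)}$.

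All but $o_\delta(1)\delta N$ late points $x$ have no late neighbour and have load at most $\delta^{-1/2}$ at radius $2$. For such $x$, the ratio of the likelihoods of $\omega$ and $\omega-x$ is $p\lambda(x)\exp(O(\sqrt\delta))$, uniformly in the labelling. Indeed, the rates of the later moves are unchanged, and the total rate changes by at most a constant times the load. Up to $o_\delta(1)$, the conditional law of the labels is therefore the one for $\omega-x$ reweighted by $\lambda(x)Y_x$.

The same likelihood ratio bounds the expected number of such $x$ for which $(x,\omega-x)$ has a given property by $O(\delta N)$ times the probability that $(v,\omega)$ has it for uniform $v$. By (iv) and (i), for all but $o_\delta(1)\delta N$ late points the conditional law on $x$ and its neighbours is thus, up to $o_\delta(1)$, proportional to
\begin{equation}\label{eq:star}
\lambda(x)\,Y_x\prod_y\mu_y^-.
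\end{equation}
The $\mu_y^-$ are known at time $1-\delta$. By martingale concentration and Lemma~\ref{lem:local}(c), the late points have their slots filled as in the $\theta$-tree, and the $\mu_y^-$ of their neighbours are independent with laws $\nu$, again up to $o_\delta(1)$. If slot $j$ is open, the marginal of~\eqref{eq:star} at $x$ is $M_{x,j}$ up to $O(\delta)$. Now (ii) and $\delta\to0$ prove the claim.

By Kolmogorov's extension theorem, the $\theta$-tree with independent pins carries messages directed towards the root which satisfy~\eqref{eq:BP}. Given a finite labelled subtree, the messages entering it are independent with laws $\nu$. By (iii), the measure $o(v,(\ell,j))\,\nu_{v,(\ell,j)}(dM)$ equals $M(\ell)$ times a measure which does not depend on $\ell$. Let $\cZ$ consist of the shape of the tree, the positions, the pins, and these messages. Bayes' formula shows that the labels on a ball around the root have conditional law, given $\cZ$, proportional to
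\begin{equation}\label{eq:post}
\prod_{\text{points}}d\,Y_y\prod_{\text{blocks in the ball}}\frac b{\prod_id}\prod_{\text{other slots}}Z_{y,i}.
\end{equation}
The same holds for the tree rooted at a factor. By~\eqref{eq:star} and (ii), the single-point marginals at a point or on a factor have the same joint law in the tree as in $G$.

\step{Step 3: An upper bound for the entropy}
In the tree define
\[
\cB=\int_\phi\HH(X_\phi\mid\cZ)-(D-1)\int_x\HH(X_x\mid\cZ),
\]
which depends on the outcome through $\nu$. We claim that $\psi(h)\le\EE\cB$.

Label $G$ by $s$ independent samples of $X$ given $\cG_h$. By Lemma~\ref{lem:gain}(c), the mean of~\eqref{eq:S} for this labelling is at least $s\psi(h)-O(1)$. By (iii) and concavity, its integral over points is at least $s\sum_x\HH(\mu_x)/N$. The $s$ samples on a factor can be described by their empirical distribution and their order. So its integral over factors has mean at most $s\,\EE\sum_\phi\HH(\mu_\phi)/N+O(\log s)$. Letting $s\to\infty$ gives
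\[
\psi(h)\le\frac1N\EE\Big(\sum_\phi\HH(\mu_\phi)-(D-1)\sum_x\HH(\mu_x)\Big).
\]
The terms for points and open slots agree with those in $\cB$. For a block $e$, bound $\HH(\mu_e)+\EE_{\mu_e}\log b$ by its maximum over all laws with the same single-point marginals. This maximum is continuous in the marginals. In the tree it is attained, because by~\eqref{eq:post} the law on $e$ is $b$ times a product of single-point functions. The average of $\log b$ is determined by $\theta$ in both cases, and the claim follows.

\step{Step 4: The messages are local}
Identify labels with indicator vectors. For the root $x$ let
\[
\chi_r=\int_x\sum_{y\text{ at distance }r}\|\Cov(X_x,X_y\mid\cZ)\|^2.
\]
Take differentiability points $h'\downarrow h$ of $\psi$. Step~2 applies equally to the pair of marginals for $h$ and $h'$, and gives a tree carrying both families of messages. There the $h'$-marginal at $x$ is the conditional law given all these data. Consider the event that exactly one new clock rings within distance $r$ of $x$. It shows that the entropy at $x$ drops from $h$ to $h'$ by at least
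\[
(1-O_r(h'-h))(h'-h)\int_x\sum_{y\text{ within distance }r}\II(X_x;X_y\mid\cZ).
\]
The mean of this drop is $\psi'(h')-\psi'(h)=O(h'-h)$. By Fatou's lemma and Pinsker's inequality, $\EE\sum_r\chi_r<\infty$. We fix an outcome $\nu$ with $\cB\ge\psi(h)$ and $\chi_r\to0$.

Changing one input $Z_{y,i}$ by a vector $\Delta$ reweights~\eqref{eq:post} by a function of $X_y$. If the input stays bounded away from $0$ and $\infty$, the marginal at the root changes by
\begin{equation}\label{eq:infl}
O\big(\|\Delta\|\,\|\Cov(X_x,X_y\mid\cZ)\|\big),
\end{equation}
with a constant independent of the distance. The same estimates apply to $M_{x,j}$, which is the marginal when slot $j$ is open, an event of probability bounded below. Given the labelled and pinned $r$-ball, the inputs on its boundary are independent. By the Efron--Stein inequality, the conditional variance of $M_{x,j}$ has mean $O(\chi_r)$. Hence \emph{all messages are measurable functions of the labelled and pinned tree}.

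\step{Step 5: The labelling}
Choose $r$ large and then $\eta$ small. For each occupied slot let $W_{x,j}=\lfloor Z_{x,j}/\eta+\xi_{x,j}\rfloor$, coordinatewise, where the $\xi_{x,j}$ are independent and uniform in $[0,1]^L$. Let $B_{x,j}$ record the branch at slot $j$ up to depth $r$. It shows the slots, the colours used by $\theta$, the functions $Y_y$, and the values $W$ directed towards $x$. We consider the labelling $U_x=(Y_x,B_{x,1},\dots,B_{x,D})$, which has a finite alphabet.

For a factor $\phi$ let $C_\phi$ consist of the $Y_x$ and $B_{x,i}$ with $x\in\phi$, except for the slots of $\phi$ itself. For an open slot $C_\phi$ determines $U_\phi$. For a block $e$ we need in addition the values $W_e$ in its own $k$ slots. Given its label and position, the branches and the pin at a point are independent. Write $\HH(C_\phi\mid\phi)=\II(X_\phi;C_\phi\mid\phi)+\HH(C_\phi\mid X_\phi,\phi)$, and likewise for $U_x$. In~\eqref{eq:S} each branch entropy then occurs $D-1$ times with each sign, and we obtain
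\begin{equation}\label{eq:SU}
S(U)\le S(\theta)-\Big(\int_\phi\HH(X_\phi\mid C_\phi,\phi)-(D-1)\int_x\HH(X_x\mid U_x,x)\Big)+h_2(\exp(-h))+\int_e\HH(W_e\mid C_e,e).
\end{equation}
As $\eta\to0$ the bracket tends to $\cB$. Indeed, $C_\phi$ and $U_x$ are randomised functions of $\cZ$ which determine the relevant marginals up to $O(\eta)$.

Let $\mathcal N=\int_e\sum_{x\in e}\HH(W_{x,j}\mid Z_{x,j})$ be the entropy of the rounding. From $C_e$ we compute an estimate $\hat Z$ of each $Z$ in the slots of $e$, by running~\eqref{eq:BP} from the deepest values $\eta W$. Given the messages, the rounding errors are independent and centred. By~\eqref{eq:infl} and Taylor's theorem,
\[
\EE\|\hat Z/\eta-Z/\eta\|^2=O(\chi_{r-1})+O_r(\eta).
\]
Round $\hat Z$ with the same $\xi$ to obtain $\hat W$. Then $\HH(W\mid\hat Z)\le\HH(\hat W\mid\hat Z)+\HH(W-\hat W)$. The last term is small, because $W-\hat W$ is an integer vector of fixed dimension with small mean norm. The first term is close to $\HH(W\mid Z)$, because $h_2$ of the fractional part is uniformly continuous. So the last term of~\eqref{eq:SU} exceeds $\mathcal N$ by an arbitrarily small amount. For suitable $h$, $r$, and $\eta$, \eqref{eq:KLpl} now gives
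\[
\mathcal N-S(U)\ge\KL(G\|P)/N-\eps/2.
\]

By Step~4 we may approximate the messages by a local function of the labels and pins, for some refinement of the colouring of $\theta$. This changes $\mathcal N$ and $S(U)$ arbitrarily little. Along the first ultrafilter choose a refinement with the same class measures. Apply the local rule to $(G',X')$, with fresh pins and roundings, and call the resulting labelling $U'$. By Lemma~\ref{lem:evolve}, for a good enough approximation and small $\gamma$ we have $S(U')\le S(U)+\eps/4$ a.s. The independent roundings give $\HH(U'\mid G')/N\ge\mathcal N-\eps/4$. Lemma~\ref{lem:gain}(c) yields $\KL(G'\|P)/N\ge\mathcal N-S(U)-\eps/2$, as required.
\end{proof}

\subsection{Editing a nearly optimal solution}
For $I\subseteq G$ let $\val(I)$ be $|I|$ minus the number of blocks in $I$. Then $\ex(G,F)=\max_I\val(I)$. If the labels specify a subset $I$, then $\val(I)/N$ is a linear function $\val(\theta)$ of the statistic.

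\begin{proposition}\label{prop:B}
Fix an ultrafilter, let $f=\lim f_n(p)$, and let $\eps\in(0,1/2)$. There are $D$, $K$, and a soft $\theta$ with $d_*\le1$ and $\val(\theta)\ge f-4\eps$ such that, for every $\gamma>0$, some $K$-tame random timed configuration $(G',X')$ a.s.\ $\gamma$-follows $\theta$ and satisfies $\KL(G'\|P)\le\eps N$.
\end{proposition}

\begin{proof}
We choose $D$, then a small $\delta>0$, and then $\theta$. We may assume that $\gamma$ is much smaller than all of these.

\step{Step 1: The solution}
Given the slots, properness means that $G$ contains none of certain unions of two blocks. The expected number of such unions under $P$ is $O(N/D)$. By the inequalities of Harris and Jensen we can choose $D$ with $P(\text{proper})\ge\exp(-\eps^2N)$. Let $G$ have the law $P$ conditioned on being proper. By Harris' inequality it can be coupled as a subgraph of $G(n,p)$, so it is $1$-tame.

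Choose $I\subseteq G$ with probability $\exp g(G,I)$ proportional to $\exp(\val(I)/\eps)$. By~\eqref{eq:conc}, a.s.\ $\ex(G,F)/N\ge f-2\eps$, and hence $\val(I)/N\ge f-3\eps$. On proper frames, adding or deleting a point changes $g$ by at most a constant $C_0=C_0(\eps,D)$. Every random pair $(G',I')$ satisfies $\HH(I'\mid G')\le-\EE g$, that is,
\begin{equation}\label{eq:gibbs}
\KL(G'\|P)/N\le-\Ent(G',I')-\EE g(G',I')/N.
\end{equation}
For $(G,I)$ itself the right-hand side is at most $\eps^2$. This remains true after conditioning on an event of probability $\exp(-o(N))$.

\step{Step 2: Views}
Given a colouring, the \emph{view} $X_x^0$ consists of the colour of $x$ and of $1_I(x)$. The view $X^{R+1}_x$ consists of $X^0_x$ and, for each slot, either the word ``open'' or the multiset of the slots and views $X^R_y$ of the other points of its block.

Consider any configuration whose labels are possible views of depth $R$. Suppose that all colours, blocks, and open slots within distance $R$ of $x$ agree with what the adjacent labels say about them. Then the label of $x$ is its true view, by induction on the depth. We therefore have the following.
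\begin{itemize}
\item[$(*)$] If the statistic of a tame random configuration $(\tilde G,\tilde X)$ is sufficiently close to that of a labelling by views, then all but an arbitrarily small proportion of its labels are the true views of the specified pair $(\tilde G,\tilde I)$. In particular $\HH(\tilde X\mid\tilde G,\tilde I)/N$ is arbitrarily small.
\end{itemize}

For an outcome $(G,I)$ let $S_*$ be the infimum of $S(X^R)$ over all $R$ and all colourings. Lemma~\ref{lem:gain}(c) and monotone convergence give $\EE S_*\ge-\eps^2$, so $S_*$ is a.s.\ finite. Choose views $X$ with $S(X)\le S_*+\delta$. Let $\theta$ approximate their statistic as in Lemma~\ref{lem:gain}(b), with accuracy $\delta'\le\delta$. We take $\delta'$ so small that $\val(\theta)\ge f-4\eps$ and that distance $2\delta'$ in $(*)$ gives conditional entropy at most $\delta N$. After fixing the advice, the rule defining $X$ and the statistic $\theta$ are deterministic. Give $\omega=(G,X)$ independent uniform times.

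\step{Step 3: No local rule predicts $\omega$ much better than $\theta$}
We claim that for every outcome $(G,I)$, and every $\rho$ such that $\log\rho$ is a multiple of a test, a.s.
\begin{equation}\label{eq:pred}
\sA(\log\rho)-\sR(\rho-1)=\Gain_\rho-\Gain_1\le2\delta.
\end{equation}
Since $\Gain_1\ge-S_*-2\delta$, it suffices to show $\Gain_\rho\le-S_*$.

By Lemma~\ref{lem:local}(b) and (c), $\Gain_\rho$ is an $L^1$-continuous function of the densities of the $X$-labelled balls of some fixed radius. These balls are determined by views $\tilde X$ of larger depth, taken for a colouring which refines all those used so far. Run the planted process for a soft statistic $\tilde\theta$ very close to that of $\tilde X$. Reduce its labels to the alphabet of $X$ and give it new independent uniform times. By $(*)$, its gain is arbitrarily close to that of $\omega$. By $(*)$ and Lemma~\ref{lem:evolve}, its $\Ent$ is arbitrarily close to $S(\tilde X)\ge S_*$. The claim now follows from~\eqref{eq:gain}.

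Let $\gamma_1$ be much smaller than $\gamma^2$. Choose $\rho$ for which the left-hand side of~\eqref{eq:pred} is non-negative and within $\gamma_1$ of its supremum, and fix this advice too. Comparing $\rho$ with $\rho\exp(s\Phi)$, and $1$ with $\exp(s\Phi)$, gives for all tests $\Phi$ and $|s|\le1$
\[
s\big(\sA(\Phi)-\sR(\rho\Phi)\big)\le\gamma_1+s^2\sR(\rho),\qquad s\big(\sA(\Phi)-\sR(\Phi)\big)\le2\delta+s^2\sR(1).
\]
We have $\sA(1),\sR(1)\le2$, and $\Phi=-1$, $s=1/2$ shows $\sR(\rho)=O(1)$. Optimising $s$, and then using the sign of $\rho-1$ as a test, we obtain with absolute constants
\begin{equation}\label{eq:rho}
|\sA(\Phi)-\sR(\rho\Phi)|=O(\sqrt{\gamma_1}),\qquad\sR(|\rho-1|)=O(\sqrt\delta).
\end{equation}

\step{Step 4: The edited process}
We grow $\omega'=(G',X')$ alongside $\omega$. A move is \emph{shared} at time $t$ if it is available in both $\omega_t$ and $\omega_t'$ and creates the same blocks with the same ports. It then has the same $\lambda$ in both. The function $\rho$ is always evaluated in $\omega_t$. The rules are as follows.
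\begin{itemize}
\item When $\omega$ makes a shared move, $\omega'$ copies it with probability $\min\{1,1/\rho\}$. Points of $\omega$ which are not copied are \emph{rejected}.
\item In addition, $\omega'$ makes each shared move at rate $p\lambda(1-\rho)_+$ and each of its other available moves at rate $p\lambda$. Points added in this way are \emph{fresh}.
\end{itemize}
The fresh points can be selected from an independent marked copy $\Pi$ of $G(n,K'p)$, where $K'$ depends only on $\theta$. Repeated proposals of one point affect only $o(N)$ points. So $\omega'$ is $K$-tame with $K=K'+1$.

We show that $\omega'$ $\gamma$-follows $\theta$. Let $\Phi$ be a test evaluated in $\omega'$, and let $\sA'$ and $\sR'$ refer to $\omega'$. Put $\Psi=\Phi\min\{1,1/\rho\}$ on shared moves and $\Psi=0$ on the other moves of $\omega$. Martingale concentration, for the copying decisions and for the fresh moves, gives a.s.
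\[
\sA'(\Phi)-\sR'(\Phi)=\sA(\Psi)-\sR(\rho\Psi).
\]

The fate of a point depends on a ball of $\omega$, on its own marks, and on the fates of earlier points within distance two in $G\cup\Pi$. The average number of connected families of $s$ blocks at a point is $\exp(O(s))$. Hence the points arriving in a sufficiently short time interval form a.s.\ finite clusters under the relation of being within distance two. By induction over such intervals, each fate depends on a.s.\ finitely many points. Up to an arbitrarily small error, $\Psi$ is therefore a local function of the marked ball in $\omega_t\cup\Pi$ around the new point.

By Lemma~\ref{lem:local}(b) we may replace $\sA(\Psi)$ and $\sR(\rho\Psi)$ by their expectations over $\Pi$, the marks, and the times. Freeze $\omega_t$ on short time intervals, which changes few balls. Given the untimed $\omega_t$, its times are independent and uniform in $[0,t]$. Averaging over these times and the marks leaves a local function, and Lemma~\ref{lem:fresh} removes $\Pi$. So $\Psi$ can be replaced in both expectations by one and the same test, with an arbitrarily small error. By~\eqref{eq:rho}, $\omega'$ a.s.\ $\gamma$-follows $\theta$.

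\step{Step 5: Few points are edited}
Let $N\Delta_t$ be the expected number of rejected and fresh points before time $t$. In this step the implied constants depend only on $F$, $c$, and $D$, and \emph{not} on $\theta$. By Lemma~\ref{lem:evolve}, $\omega'$ grows along $\theta$ up to an error which is at most $\delta$ for small $\gamma$. So the numbers of rejected and of fresh points differ by $O(\delta N)$. By~\eqref{eq:rho} there are $O(\sqrt\delta N)$ fresh shared moves.

Apart from the negligible case $v\in\omega_t$, a move of $\omega'$ at $v$ can fail to be shared for two reasons. First, it may use a slot of a fresh point or a slot which is occupied in $\omega_t$. In the latter case the block in that slot was completed by a rejected point. So there are $O(\Delta_tN)$ such slots, and by the proof of Lemma~\ref{lem:evolve} they are filled at rate $(k-1)t^{k-2}u/o_t\le k/(1-t)$.

Second, $v$ may form a block in $\omega_t+v$ containing a rejected point. By Lemma~\ref{lem:local}(c) such blocks are independent of the blocks in $\omega_t'+v$, given the position of $v$. As in~\eqref{eq:R}, the mean total rate at $v$ is $pd_*(v)\le p$. These moves thus have total rate $O(\Delta_tN)$. Both computations hold up to errors which vanish with $\gamma$, and we obtain
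\[
\Delta_t\le C\sqrt\delta+C\int_0^t\frac{\Delta_s}{1-s}\,ds.
\]
Gronwall's inequality gives $\Delta_1\le C\sqrt\delta(1-t)^{-C}+2(1-t)+O(\delta)$ for every $t<1$. Hence $\Delta_1\to0$ as $\delta\to0$, uniformly in $\theta$.

\step{Step 6: Little entropy is lost}
Let $\varphi(x)=x\log x-x+1$. A process with conditional rates $p\tau\lambda$ has relative entropy $\EE\int\sum p\lambda\varphi(\tau)\,dt$ with respect to the process with rates $p\lambda$. If the rates are taken in a larger filtration, this is an upper bound.

Let $p\tau\lambda$ be the rates of $\omega$ given its past. Given the joint past, $\omega'$ has rates $p\tau'\lambda$, where $\tau'=\tau\min\{1,1/\rho\}+(1-\rho)_+$ on shared moves and $\tau'=1$ otherwise. Convexity gives $\varphi(\tau')\le\rho\,\varphi(\tau/\rho)$. So $\KL(\omega'\|\omega^\theta)$ is at most the relative entropy of $\omega$ with respect to the process with rates $p\rho\lambda$. Consequently,
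\[
\KL(\omega'\|\omega^\theta)/N\le-\Ent(\omega)-\EE\Gain_\rho\le-\Ent(\omega)+S(\theta)+2\delta.
\]
On the other hand, $-\Ent(\omega')\le\KL(\omega'\|\omega^\theta)/N+\EE\Gain_1(\omega')$, and the last term is at most $-S(\theta)+\delta$ by Lemma~\ref{lem:gain}(a). Thus $\Ent(\omega')\ge\Ent(\omega)-3\delta$.

Let $I'$ be the subset specified by $X'$. By $(*)$ we have $\Ent(G',I')\ge\Ent(G,I)-4\delta$. Now~\eqref{eq:gibbs} gives $\KL(G'\|P)/N\le\eps^2+4\delta+C_0\Delta_1$, which is at most $\eps$ for small $\delta$.
\end{proof}

\subsection{Conclusion of the proof}
Let $f$ and $f'$ be the limits of $f_n(p)$ along two ultrafilters. Take $\theta$ from Proposition~\ref{prop:B} along the first. By Proposition~\ref{prop:A}, we have $\KL(G^\theta\|P)/N\le2\eps$ along the second. By Lemma~\ref{lem:evolve}, a.s.\ $\ex(G^\theta,F)/N\ge\val(\theta)\ge f-4\eps$. So the event $\ex(G,F)\ge(f-5\eps)N$ has $P$-probability at least $\exp(-3\eps N)$. By~\eqref{eq:conc}, $f'\ge f-5\eps-3\sqrt\eps$ for small $\eps$. Hence $f'\ge f$, and $f'=f$ by symmetry. \qed

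\section{Proof of the new results}\label{sec:new}

\subsection{Proof of Theorems~\ref{thm:arith} and~\ref{thm:hyp}}
Let $H_n$ be the hypergraph of forbidden configurations. Put $\alpha=0$ in cases (a) and (b) and $\alpha=1/2$ in case (c). For Theorem~\ref{thm:hyp} put $\alpha=\pi(F)$ and $p_n=n^{-1/m(F)}$. In every case $p_n\to0$ and $p_n|V_n|\to\infty$, since $m(A)>1$ and $m(F)\ge1/(\ell-1)$.

It is shown in~\cite[Section~4]{Sch} that $\mathbf H$ is $\alpha$-dense and $(K,\mathbf p)$-bounded for some $K$. It is also shown there that for every $\eps$ in the stated range there is $c>0$ such that the property a.a.s.\ fails at $q=cp_n$. Using this with a slightly larger $\eps$, we find $c$ with $f_n(cp_n)>\alpha+\eps$ for large $n$. As noted after Theorem~\ref{thm:strict}, $f_n(Cp_n)<\alpha+\eps$ for some $C$. By continuity there is $\hat q_n\in[cp_n,Cp_n]$ with $f_n(\hat q_n)=\alpha+\eps$.

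\subsubsection*{The 0-statement}
By Theorem~\ref{thm:strict} and monotonicity, $f_n(q_n)\ge\alpha+\eps+\eta$ for $q_n\le(1-\delta)\hat q_n$. By~\eqref{eq:conc}, both $\ind(V_{n,q_n})$ and $|V_{n,q_n}|$ are a.a.s.\ within $o(q_n|V_n|)$ of their means. So the property a.a.s.\ fails.

\subsubsection*{The 1-statement}
Apply Theorem~\ref{thm:strict} at $(1+\delta)\hat q_n$ with $\eps/2$ and $\delta/(1+\delta)$. For some $\eta>0$ it gives
\[
f_n\big((1+\delta)\hat q_n\big)\le\alpha+\eps-\min\{\eta,\eps/2\}.
\]
Monotonicity extends this to all larger $q_n$, and~\eqref{eq:conc} completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:const}}
Let $f_F(c)$ be the limit in Theorem~\ref{thm:limit}. Convergence in probability follows from~\eqref{eq:conc}. As $f_F(c)$ is non-increasing and $cf_F(c)$ is non-decreasing, $f_F$ is continuous. Deleting one edge from every copy of $F$ shows $f_F(c)\to1$ as $c\to0$. By Theorem~\ref{thm:strict}, $f_F$ is strictly decreasing wherever it exceeds $\pi(F)$, and its limit at infinity is at most $\pi(F)$. Hence $f_F(c^*)=\pi(F)+\eps$ has exactly one solution. Since $f_n(\hat q_n)=\pi(F)+\eps$ and $f_n$ is monotone, $\hat q_nn^{1/m(F)}\to c^*$. \qed

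\begin{thebibliography}{99}
\bibitem{AC} D.~Achlioptas and A.~Coja-Oghlan, \emph{Algorithmic barriers from phase transitions}, Proc.\ 49th FOCS (2008), 793--802.
\bibitem{AB} D.~Aldous and A.~Bandyopadhyay, \emph{A survey of max-type recursive distributional equations}, Ann.\ Appl.\ Probab.\ \textbf{15} (2005), 1047--1110.
\bibitem{ABLM} P.~Allen, J.~B\"ottcher, J.~Lada, and D.~Mergoni Cecchelli, \emph{A generalised transference principle}, arXiv:2608.17982.
\bibitem{BBS} \'A.~Backhausz, C.~Bordenave, and B.~Szegedy, \emph{Typicality and entropy of processes on infinite trees}, Ann.\ Inst.\ Henri Poincar\'e Probab.\ Stat.\ \textbf{58} (2022).
\bibitem{BMS} J.~Balogh, R.~Morris, and W.~Samotij, \emph{Independent sets in hypergraphs}, J.\ Amer.\ Math.\ Soc.\ \textbf{28} (2015), 669--709.
\bibitem{BGT} M.~Bayati, D.~Gamarnik, and P.~Tetali, \emph{Combinatorial approach to the interpolation method and scaling limits in sparse random graphs}, Ann.\ Probab.\ \textbf{41} (2013), 4080--4115.
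\bibitem{BC} C.~Bordenave and P.~Caputo, \emph{Large deviations of empirical neighborhood distribution in sparse random graphs}, Probab.\ Theory Related Fields \textbf{163} (2015), 149--222.
\bibitem{Bow} L.~Bowen, \emph{A measure-conjugacy invariant for free group actions}, Ann.\ of Math.\ \textbf{171} (2010), 1387--1400.
\bibitem{CKPZ} A.~Coja-Oghlan, F.~Krzakala, W.~Perkins, and L.~Zdeborov\'a, \emph{Information-theoretic thresholds from the cavity method}, Adv.\ Math.\ \textbf{333} (2018), 694--795.
\bibitem{CG} D.~Conlon and W.~T.~Gowers, \emph{Combinatorial theorems in sparse random sets}, Ann.\ of Math.\ \textbf{184} (2016), 367--454.
\bibitem{DK} B.~DeMarco and J.~Kahn, \emph{Mantel's theorem for random graphs}, Random Structures Algorithms \textbf{47} (2015), 59--72.
\bibitem{ES} G.~Elek and B.~Szegedy, \emph{A measure-theoretic approach to the theory of dense hypergraphs}, Adv.\ Math.\ \textbf{231} (2012), 1731--1772.
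\bibitem{Fri} E.~Friedgut, \emph{Sharp thresholds of graph properties, and the $k$-SAT problem}, with an appendix by J.~Bourgain, J.\ Amer.\ Math.\ Soc.\ \textbf{12} (1999), 1017--1054.
\bibitem{FKSS} E.~Friedgut, E.~Kuperwasser, W.~Samotij, and M.~Schacht, \emph{Sharp thresholds for Ramsey properties}, arXiv:2207.13982.
\bibitem{HS} I.~Hoshen and W.~Samotij, \emph{Simonovits's theorem in random graphs}, arXiv:2308.13455.
\bibitem{JPPS} M.~Jenssen, W.~Perkins, A.~Potukuchi, and M.~Simkin, \emph{Lower tails for triangles inside the critical window}, arXiv:2411.18563.
\bibitem{KLR} Y.~Kohayakawa, T.~\L uczak, and V.~R\"odl, \emph{On $K^4$-free subgraphs of random graphs}, Combinatorica \textbf{17} (1997), 173--213.
\bibitem{KP} M.~Kwan and H.~T.~Pham, \emph{Nonlinear lower-tail large deviations at criticality}, arXiv:2610.10233.
\bibitem{Mon} A.~Montanari, \emph{Estimating random variables from random sparse observations}, Eur.\ Trans.\ Telecommun.\ \textbf{19} (2008), 385--403.
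\bibitem{Nen} R.~Nenadov, \emph{Simplified dense model theorem for random discrete structures}, arXiv:2610.39176.
\bibitem{ST} D.~Saxton and A.~Thomason, \emph{Hypergraph containers}, Invent.\ Math.\ \textbf{201} (2015), 925--992.
\bibitem{Sch} M.~Schacht, \emph{Extremal results for random discrete structures}, Ann.\ of Math.\ \textbf{184} (2016), 333--365.
\end{thebibliography}

\end{document}
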